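\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Ip}[1]{\big\langle#1\big\rangle}
\newcommand{\nr}[1]{\|#1\|_{(\rho)}}

\begin{document}

\title[Disorder chaos at the central limit scale]
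{Disorder Chaos in the SK Model Occurs at the Central Limit Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two Sherrington--Kirkpatrick systems with zero field and disorder correlation $\rho<1$ have an asymptotically Gaussian overlap of order $N^{-1/2}$. This holds at every positive temperature, and $1-\rho$ may be polynomially small. Consequently, for fixed $\rho$, the fluctuations of the free energy on any diverging scale are asymptotically independent of the perturbed disorder.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model}
This paper determines the rate of disorder chaos in the Sherrington--Kirkpatrick (SK) model without external field. Let $g=(g_{ij})_{i<j\le N}$ be independent standard Gaussians. Extend $g$ to a symmetric matrix with zero diagonal, and put $W=g/\sqrt N$. At inverse temperature $\beta>0$, the Hamiltonian, the free energy and the Gibbs measure on $\{\pm1\}^N$ are
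\[
H_g(\sigma)=\sum_{i<j}W_{ij}\sigma_i\sigma_j,\qquad
F(g)=\log\sum_\sigma e^{\beta H_g(\sigma)},\qquad
G_g(\sigma)=e^{\beta H_g(\sigma)-F(g)}.
\]
For $\rho\in[0,1]$, let $g'=\rho g+\sqrt{1-\rho^2}\,\tilde g$, with $\tilde g$ an independent copy of $g$. Given the disorder, draw independent replicas $\sigma=\sigma^1,\sigma^2,\dots$ from $G_g$ and $\sigma'=\sigma'^1,\sigma'^2,\dots$ from $G_{g'}$, and let $\ip{\cdot}$ be the average over all of them. We write
\[
s^a=\sigma^a/\sqrt N,\qquad s'^a=\sigma'^a/\sqrt N,\qquad s=s^1,\qquad
R_{ab}=s^a\cdot s'^b,\qquad R=R_{11}.
\]

Chatterjee \cite{Cha09,Cha14} proved that the model is chaotic: for fixed $\beta$ and $\rho<1$, one has $\EE\ip{R^2}=O(N^{-\theta})$ with an exponent $\theta>0$ that tends to zero as $\rho\to1$. For independent systems, $\EE\ip{R^2}=1/N$. The question is whether the order $1/N$ persists for every $\rho<1$, even though at low temperature each system has a nontrivial overlap with itself. We show that it does.

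\subsection{Main result}
Let $U_k$ be the Chebyshev polynomials of the second kind for $[-2,2]$, given by $U_0=1$, $U_1=x$ and $U_{k+1}=xU_k-U_{k-1}$. Set
\[
a_k=\EE\Ip{s\cdot U_k(W)s}.
\]
These numbers depend on $N$ and $\beta$, and involve only one system.

\begin{theorem}\label{t.main}
There are absolute constants $\kappa,c>0$ for which the following holds for all large $N$. Let $\beta\le N^c$ and $0\le\rho\le1-N^{-c}$, and put
\[
L=\lfloor N^\kappa\rfloor,\qquad \chi=\sum_{k=0}^{L-1}\rho^ka_k^2 .
\]
Then, for every integer $1\le p\le N^c$,
\begin{equation}\label{e.moments}
\EE\Ip{(\sqrt N R)^{2p}}=\big(1+O(N^{-c})\big)\,(2p-1)!!\,\chi^p,
\end{equation}
and
\begin{equation}\label{e.chi}
1\le\chi\le\big(1+O(N^{-c})\big)\frac{1+\rho}{(1-\rho)^3}.
\end{equation}
The implied constants are absolute. In particular, under $\EE\ip{\cdot}$, the variable $R\sqrt{N/\chi}$ converges in law to a standard Gaussian.
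\end{theorem}

Note that the bound \eqref{e.chi} does not involve the temperature. The theorem limits what $g'$ can reveal about the free energy of $g$.

\begin{corollary}\label{c.indep}
Let $N,\beta,\rho$ be as in Theorem~\ref{t.main}, and let $h:\R\to\R$ be $1$-Lipschitz. Then
\begin{equation}\label{e.cov}
\Var\,\EE\big[h(F(g))\,\big|\,g'\big]
\le\cov\big(h(F(g)),h(F(g'))\big)
\le\frac{2\beta^2}{(1-\rho)^2}.
\end{equation}
Hence, if $\ell_N(1-\rho)/\beta\to\infty$, then $(F(g)-\EE F)/\ell_N$ is asymptotically independent of $g'$, in the sense that
\[
\sup_{|\psi|\le1}\Big|\cov\Big(h\Big(\frac{F(g)-\EE F}{\ell_N}\Big),\psi(g')\Big)\Big|\longrightarrow0 .
\]
\end{corollary}

\begin{proof}
The first two quantities in \eqref{e.cov} weight the $k$th Wiener chaos of $h(F)$ by $\rho^{2k}$ and $\rho^k$ respectively, which gives the first inequality. For the second, we may take $h$ smooth. We use the Gaussian identity
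\begin{equation}\label{e.price}
\tfrac{\dd}{\dd\rho}\EE\big[f_1(g)f_2(g')\big]=\EE\big[\nabla f_1(g)\cdot\nabla f_2(g')\big].
\end{equation}
Here $\nabla F(g)\cdot\nabla F(g')=\frac{\beta^2}{2}(N\ip{R^2}-1)$. Since $\ip{R^2}$ is nonnegative, the two factors $h'$ can be discarded; nonlinear observables are handled in the same way in \cite[Section~2.3]{GuT25}. The derivative of the covariance at correlation $r\le\rho$ is therefore at most
\[
\tfrac{\beta^2}{2}\big(N\EE\ip{R^2}+1\big)\le2\beta^2(1+r)(1-r)^{-3}.
\]
Integrating over $[0,\rho]$ proves \eqref{e.cov}. The last assertion follows by rescaling $h$ and applying the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Discussion of the free energy}
Taking $h(x)=x$ in \eqref{e.cov} shows that, for fixed $\beta$, the free energy is noise sensitive in the sense of \cite{BKS99} whenever its variance diverges. For fixed $\beta>1$, the asymptotics $\Var F=N^{1/3+o(1)}$ are announced in \cite{OAI26}. Granting them, the correlation of $F(g)$ and $F(g')$ vanishes already when $1-\rho$ is a small negative power of $N$. We have not checked that preprint, and none of our proofs uses it.

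The part of $F$ that survives the noise can be identified. For $k\ge3$, let $C_k(g)$ be the sum of $\prod_{e\in\gamma}g_e$ over the $k$-cycles $\gamma$ of the complete graph, normalized to have variance one. Let $C_2(g)$ be $\sum_e(g_e^2-1)$, normalized likewise. We prove in Appendix~\ref{s.cycles} that, for fixed $\beta$ and $\rho<1$,
\begin{equation}\label{e.cycles}
\lim_{K\to\infty}\limsup_{N\to\infty}\,
\EE\Big|\EE[F(g)|g']-\EE F-\sum_{k=2}^K\frac{\beta a_{k-1}\rho^k}{\sqrt{2k}}\,C_k(g')\Big|^2=0 .
\end{equation}
Aizenman, Lebowitz and Ruelle \cite{ALR87} showed that cycles account for the fluctuations of $F$ when $\beta<1$. By \eqref{e.cycles}, after any fixed amount of smoothing they do so at all temperatures.

Integrating \eqref{e.price} up to $\rho=1$ also gives $\Var F=O(\beta^2N^{1-c})$ for $\beta\le N^c$, with no appeal to the Parisi formula. We have not optimized $c$. We do not claim that the power $3$ in \eqref{e.chi} is sharp or that $a_k$ converges as $N\to\infty$, and the proof does not cover ground states or an external field.

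\subsection{Related literature}
Chaos in spin glasses was predicted in \cite{FH86,BM87}. After Chatterjee's work, W.-K.~Chen \cite{Che13,Che14} treated external fields and mixed even-spin models, with exponential bounds on deviations of the overlap of order one. The zero-temperature case was studied in \cite{CHL18}, and Eldan \cite{Eld20} gave a short argument for general mixed $p$-spin models. The variance estimate of \cite{OAI26}, combined with the equivalence between chaos and superconcentration \cite{Cha14}, gives $\EE\ip{R^2}\le N^{-2/3+o(1)}$ for fixed $\beta>1$ and $\rho<1$. To our knowledge, the order $1/N$ was previously available only at high temperature \cite[Chapter~1]{Tal11} or for $\rho$ small in terms of $\beta$.

Our starting estimate is the quadratic coupling argument of Guerra and Toninelli \cite{GT02} and Lata\l a (see \cite{Tal11}). Its combination with interpolation in $\rho$ is due to Chatterjee. We also use the cavity method \cite{Tal11}, and the fact that the disorder seen from a Gibbs sample is uniformly log-concave; for the latter see, for example, \cite[Section~4]{EA26}. The link between Chebyshev polynomials and non-backtracking paths is classical; see \cite{FS10}.

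The new step is a cavity expansion that can be iterated at low temperature. Each step of the usual expansion costs a factor $\beta$ and adds replicas. We integrate by parts after every step, which trades the added replicas for a Chebyshev polynomial of $W$. After $k$ steps only two replicas remain, with coefficients of size $\beta k$, so the factor $\rho^k$ dominates for every $\rho<1$.

\section{Proof of Theorem~\ref{t.main}}

Throughout, $\kappa\le1/100$, $\beta\le L$, and $N$ is large in terms of $\kappa$. We write $A\lesssim B$ if $|A|\le L^CB$ for an absolute constant $C$ that does not depend on $\kappa$. Only finitely many such constants occur, and $\kappa$ is chosen small in terms of them. Tensors and matrices carry the Euclidean norm $|\cdot|$ unless the operator norm is indicated.

\subsection{Reduction to a moment recursion}
Let $f$ be a square integrable function of $g$ with values in a Euclidean space. Its Hermite coefficients $\hat f(\alpha)$ are indexed by loopless multigraphs $\alpha$ on $\{1,\dots,N\}$. With $|\alpha|$ the number of edges, define the seminorm
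\begin{equation}\label{e.norm}
\nr{f}^2=\EE\big[f(g)\cdot f(g')\big]=\sum_\alpha\rho^{|\alpha|}|\hat f(\alpha)|^2 .
\end{equation}
Put $m_q=m_q(\rho)=\EE\ip{|R|^q}$. For even $q$, we have $m_q=\nr{\ip{s^{\otimes q}}}^2$. Thus $m_q$ is nondecreasing in $\rho$, and the Cauchy--Schwarz inequality and $m_q(1)\le1$ give
\begin{equation}\label{e.interp}
m_q(\sqrt\rho)\le m_q(\rho)^{1/2},\qquad q\text{ even}.
\end{equation}
The Hamiltonian is unchanged when $\sigma_i$ and all $g_{il}$, $l\neq i$, change sign. By this gauge symmetry, $\sigma$ and $\sigma'$ are independent and uniform when $\rho=0$, so $m_2\ge1/N$ for all $\rho$. Since increasing functions of $|R|$ are positively correlated,
\begin{equation}\label{e.lower}
m_{q+2}\ge m_q/N,\qquad m_q\ge m_{2q}\ge N^{-q},\qquad q=0,1,2,\dots
\end{equation}

The estimate to be proved is that, for $\rho\le1-L^{-1/2}$ and odd $n\le L$,
\begin{equation}\label{e.key}
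m_{n+1}-\frac{n\chi}{N}\,m_{n-1}\lesssim(m_{n+1}m_{n+2})^{1/2}.
\end{equation}
The bounds \eqref{e.chi} follow from $a_0=1$, Lemma~\ref{l.cheb}\eqref{i.size} below, and $\sum_k(k+1)^2\rho^k=(1+\rho)(1-\rho)^{-3}$. That lemma also gives $\chi\lesssim1$. We now deduce \eqref{e.moments} from \eqref{e.key}. Take $\kappa$ so small that the factor $L^C$ in \eqref{e.key} is at most $N^{1/100}$, and $2L\chi\le N^{1/10}$.

\begin{lemma}\label{l.upgrade}
Assume \eqref{e.key}. Let $\rho\le1-L^{-1/2}$, let $1\le p\le L/2$ be an integer, and suppose that $m_{8p}\le N^{-1.8p}$. Then
\begin{equation}\label{e.stein}
m_{n+1}=\big(1+O(N^{-1/100})\big)\frac{n\chi}{N}\,m_{n-1}\qquad\text{for all odd }n<2p,
\end{equation}
and $m_{2p}\le N^{-0.9p}$.
\end{lemma}

\begin{proof}
By Markov's inequality, the event $|R|>N^{-1/20}$ has probability at most $N^{-1.4p}$. As $m_{n+1}\ge m_{2p}\ge N^{-p}$,
\[
m_{n+2}\le N^{-1/20}m_{n+1}+N^{-1.4p}\le2N^{-1/20}m_{n+1}.
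\]
The error in \eqref{e.key} is thus at most $N^{-1/100}m_{n+1}$, which proves \eqref{e.stein}. In particular, $m_{n+1}\le N^{-0.9}m_{n-1}$, and we multiply these inequalities.
\end{proof}

We need one value of $\rho$ to start from. Let $\Phi=e^{\lambda NR^2}$ with $\lambda\ge0$ fixed. By \eqref{e.price},
\[
\tfrac{\dd}{\dd\rho}\EE\ip{\Phi}
=\tfrac{\beta^2N}{2}\,\EE\Ip{\Phi\,(R_{11}^2-R_{12}^2-R_{21}^2+R_{22}^2)}
\le\beta^2N\,\EE\ip{\Phi R^2}.
\]
The inequality holds because $R_{22}$ has the law of $R$ and $\Phi$ increases with $R^2$. Hence $\EE\ip{\exp((\frac14-\beta^2\rho)NR^2)}$ is nonincreasing while $\beta^2\rho\le\frac14$, and at $\rho=0$ it is at most $\sqrt2$. With $\rho_0=1/(8L^2)$, we obtain
\begin{equation}\label{e.start}
m_{2p}(\rho_0)\le\sqrt2\,p!\,(8/N)^p\le N^{-0.9p},\qquad 1\le p\le L.
\end{equation}

Let $J$ be the largest integer with $16^J\le L/2$. For $0\le j\le J$, set
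\[
\rho_j=\rho_0^{\,2^{-j}},\qquad p_j=4^{2J-j}.
\]
Since $2^J$ is of order $L^{1/4}$, we have $L^{-1/2}\le1-\rho_J\le N^{-\kappa/5}$ and $p_J\ge N^{\kappa/5}$. We claim that $m_{2p_j}(\rho_j)\le N^{-0.9p_j}$ for all $j\le J$. For $j=0$ this is \eqref{e.start}. If it holds for some $j<J$, then \eqref{e.interp} and monotonicity give
\[
m_{8p_{j+1}}(\rho)\le N^{-1.8p_{j+1}}\qquad\text{for all }\rho\le\rho_{j+1},
\]
and Lemma~\ref{l.upgrade} yields the claim for $j+1$. The last step of this induction also yields \eqref{e.stein} for all $\rho\le\rho_J$ and odd $n<2p_J$. Multiplying these relations proves \eqref{e.moments} with $c=\kappa/5$.

\subsection{Properties of the disorder and of replica averages}
Write $\partial_{il}=\partial_{li}$ for the derivative in $g_{il}$, with $\partial_{ii}=0$. Put
\[
\nabla_i=(\partial_{il})_{l\le N},\qquad \cD_{il}=N^{-1/2}\partial_{il},\qquad
(\cD A)_{ij}=\sum_l\cD_{il}A_{lj},
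\]
where $A$ is a matrix-valued function of $g$. From now on $U_k$ stands for $U_k(W)$, and $\Lambda=\max_{k\le L}\|U_k\|_\op$. Let $P=L^2$, and let $\|\cdot\|_r$ denote the $L^r$ norm under $\EE\ip{\cdot}$. All functions differentiated below are smooth, with derivatives of polynomial growth.

We use two standard facts. First, a GOE matrix with off-diagonal variance $1/N$ has expected largest eigenvalue at most $2$ \cite[Theorem~II.11]{DS01}. By Jensen's inequality the same holds for $W$, so Gaussian concentration gives
\begin{equation}\label{e.edge}
\PP(\|W\|_\op>2+x)\le2e^{-Nx^2/4},\qquad x\ge0.
\end{equation}
Second, if a probability measure $\nu$ has density $e^{-V}$ with $\nabla^2V\ge\mathrm{Id}$, then by \cite{BE85,AS94},
\begin{equation}\label{e.conc}
\|f-\nu f\|_{L^r(\nu)}\le\sqrt r\,\|\nabla f\|_{L^r(\nu)},\qquad r\ge2.
\end{equation}

\begin{lemma}\label{l.cheb}
The following hold for $0\le k<L$.
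\begin{enumerate}
\item\label{i.size} $\|\Lambda\|_{10P}\lesssim1$ and $|a_k|\le(1+O(N^{-1/8}))(k+1)$.
\item\label{i.der} For fixed unit vectors $x,y$,
\[
|\nabla(x\cdot U_ky)|\lesssim\Lambda^2N^{-1/2},\qquad
\|\nabla^2(x\cdot U_ky)\|_\op\lesssim\Lambda^3N^{-1}.
\]
\item\label{i.rec} $WU_k-\cD U_k=U_{k+1}+B_k$, where $\big\|\|B_k\|_\op\big\|_P\lesssim N^{-1}$.
\item\label{i.conc} $\|s\cdot U_ks-a_k\|_P\lesssim N^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{i.size} Let $\xi=(\|W\|_\op-2)_+$. The formula $U_k(z+z^{-1})=\sum_{j=0}^kz^{k-2j}$ gives $\|U_k\|_\op\le(k+1)e^{L\sqrt\xi}$ for $k\le L$. By \eqref{e.edge}, $\EE e^{\lambda\xi}=1+O(\lambda/\sqrt N)$ for $0\le\lambda\le\sqrt N$. Since $L\sqrt\xi\le N^{-1/8}+L^2N^{1/8}\xi$, it follows that $\|e^{L\sqrt\xi}\|_{10P}=1+O(N^{-1/8})$.

\eqref{i.der} Differentiating the formal series $\sum_kz^kU_k=(1-zW+z^2)^{-1}$ shows that the derivative of $U_k$ with respect to $W$ in a direction $E$ is
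\begin{equation}\label{e.dU}
\sum_{u+v=k-1}U_uEU_v .
\end{equation}
A unit direction in $g$ corresponds to $|E|=\sqrt{2/N}$. Apply \eqref{e.dU} once and then twice.

\eqref{i.rec} Let $\tr=N^{-1}\Tr$. By \eqref{e.dU},
\begin{equation}\label{e.DU}
\cD U_k=\sum_{u+v=k-1}\Big((\tr U_u)\,U_v+\tfrac1NU_uU_v-\tfrac2N\operatorname{diag}(U_u)\,U_v\Big).
\end{equation}
For $k\ge1$, the first summand at $u=0$ is $U_{k-1}$, while $B_0=0$. It therefore suffices to show $\|\tr U_u\|_{2P}\lesssim1/N$ for $1\le u<L$. By \eqref{e.dU}, $|\nabla\tr U_u|\lesssim\Lambda^2/N$, so \eqref{e.conc} gives this bound for $\tr U_u-b_u$, where $b_u=\EE\tr U_u$.

For the means, $b_0=1$, $b_1=0$ and $b_2=-1/N$. Gaussian integration by parts gives $\EE\tr(WU_k)=\EE\tr(\cD U_k)$. Together with \eqref{e.DU} and the concentration just proved, this yields, for $k\ge2$,
\[
|b_{k+1}-b_{k-1}|\le\sum_{u+v=k-1,\ u,v\ge1}|b_ub_v|+\eta,\qquad\eta=L^C/N.
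\]
For small $\kappa$ we have $4L^3\eta\le1$, and induction gives $|b_k|\le2k\eta$ for $k\ge1$.

\eqref{i.conc} Under $\EE\ip{\cdot}$, the array $K=(g_{ij}\sigma_i\sigma_j)$ has density $2^NG_K(\mathbf1)$ with respect to the standard Gaussian measure, by gauge symmetry. Since $H_K(\mathbf1)$ is linear in $K$ and $F$ is convex, \eqref{e.conc} applies to the law of $K$. Moreover, $s\cdot U_ks=N^{-1}\mathbf1\cdot U_k(K/\sqrt N)\mathbf1$, and $K$ has the same spectrum as $g$. The claim follows from \eqref{i.size} and \eqref{i.der}.
\end{proof}

We next set up a power counting rule. Call a function of $g$ a \emph{term of order $d$} if, up to the ordering of the tensor factors, it has the form
\[
\Ip{\phi\otimes s^{e_1}\otimes\dots\otimes s^{e_q}},\qquad
\|\phi\|_P\lesssim N^{-j/2},\qquad q+2j\ge d .
\]
Here $j\ge0$ and $q\le2L$ are integers, and the coefficient $\phi$ is a scalar or tensor depending on $g$ and finitely many replicas from $G_g$. We write $\cO_d$ for any function $Y$ with $\nr{Y}^2\lesssim m_d$.

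\begin{lemma}\label{l.count}
Every term of order $d$ is $\cO_d$.
\end{lemma}

\begin{proof}
Let $\phi'$ be the coefficient evaluated in the second system. By H\"older's inequality and $|R_{ee}|\le1$, the squared seminorm is
\[
\EE\Ip{(\phi\cdot\phi')R_{e_1e_1}\cdots R_{e_qe_q}}\le\|\phi\|_P^2\,m_q^{1-2/P}.
\]
By \eqref{e.lower}, $m_q^{-2/P}\le N^{4/L}\le2$ and $N^{-j}m_q\le m_{q+2j}\le m_d$.
\end{proof}

If $f$ depends on $g$ and on the first $r$ replicas, then
\begin{equation}\label{e.gibbs}
\nabla_i\ip{f}=\ip{\nabla_if}+\beta\Big\langle\Big(\sum_{e=1}^r\sigma_i^es^e-r\sigma_i^{r+1}s^{r+1}\Big)\otimes f\Big\rangle .
\end{equation}
The $i$th coordinate of the vector in parentheses vanishes, in agreement with $\partial_{ii}=0$. Thus $\nabla_i$ either acts on the coefficient or adds a spin factor.

Let $\EE_i$ integrate out $(g_{il})_{l\ne i}$, and let $d_i(\alpha)$ be the degree of $i$ in $\alpha$. The operator $\EE_i$ retains the Hermite coefficients with $d_i=0$. Inserting the weight $d_i$ in the sum \eqref{e.norm} produces $\rho\nr{\nabla_if}^2$, and inserting $d_i(d_i-1)$ produces $\rho^2\nr{\nabla_i^2f}^2$. Since $|\mathbf1_{d\ge1}-d|\le d(d-1)$ for integers $d\ge0$,
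\begin{equation}\label{e.cavity}
\Big|\nr{f}^2-\nr{\EE_if}^2-\rho\nr{\nabla_if}^2\Big|\le\nr{\nabla_i^2f}^2 .
\end{equation}
Similarly, for all $i,j$, possibly equal,
\begin{equation}\label{e.poincare}
\nr{f-\EE_i\EE_jf}^2\le\nr{\nabla_if}^2+\nr{\nabla_jf}^2 .
\end{equation}
A bar will denote the average of a family over its site index $i$.

\begin{lemma}\label{l.site}
Let $q\le L$ and $f_i=\ip{w_i\,(s^1)^{\otimes q}}$. Suppose that $w_i$ is a sum of at most two expressions of the form
\[
\lambda\,(s^a\cdot U_ks^b)\prod_{e\in I}\sigma_i^e,\qquad
|\lambda|\le L,\quad k<L,\quad a,b\in\{1,2\},\quad I\subset\{1,2\},
\]
whose parameters do not depend on $i$. Put $z_i=\nabla_if_i$. Then, for all $i,j,j'$,
\begin{gather}
\nabla_jf_i=\cO_{q+1},\qquad\nabla_j\nabla_{j'}f_i=\cO_{q+2},\label{e.derivs}\\
f_i-\bar f=\cO_{q+1},\qquad z_i-\bar z=\cO_{q+2}.\label{e.exchange}
\end{gather}
\end{lemma}

\begin{proof}
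By Lemma~\ref{l.cheb}, $\|w_i\|_P\lesssim1$ and $\|\nabla_jw_i\|_P\lesssim N^{-1/2}$. The $N\times N$ matrix $\nabla_j\nabla_{j'}w_i$ has operator norm $\lesssim\Lambda^3/N$, so $\|\nabla_j\nabla_{j'}w_i\|_P\lesssim N^{-1/2}$ as well. When we apply \eqref{e.gibbs} once or twice, every term in which $w_i$ is differentiated thus has order $q+2$. In the other terms, each derivative adds a spin factor. This proves \eqref{e.derivs}.

For \eqref{e.exchange}, it suffices to bound $f_i-f_j$ and $z_i-z_j$ for $i\ne j$. Let $\Pi$ retain the entries of a tensor whose indices all avoid $\{i,j\}$. Exchanging the labels $i$ and $j$ maps $\Pi f_i$ to $\Pi f_j$, and only permutes the variables integrated out by $\EE_i\EE_j$. Therefore $\EE_i\EE_j\Pi(f_i-f_j)=0$, and the same holds for $z$. By \eqref{e.poincare} and \eqref{e.derivs},
\[
\Pi(f_i-f_j)=\cO_{q+1},\qquad\Pi(z_i-z_j)=\cO_{q+2}.
\]
The remaining entries are covered by at most $2(q+1)$ slices, each obtained by setting one index equal to $i$ or $j$. Fixing the index of a spin factor replaces that factor by $\pm N^{-1/2}$, which raises the order by one. This handles $f_i$, and the terms of $z_i$ with $q+1$ spin factors. The other term of $z_i$ already has order $q+2$.
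\end{proof}

The last lemma controls the error in integrating by parts. For a tensor-valued function $V$ with two distinguished indices $i,j$, define
\[
\dv V=\sum_{i,j}(W_{ij}-\cD_{ij})V(i,j).
\]

\begin{lemma}\label{l.div}
Let $V=\ip{U_ks^1\otimes s^{e_1}\otimes\dots\otimes s^{e_q}}$, where $k<L$, $1\le q\le L+2$ and $e_1,\dots,e_q\in\{1,2\}$. For any two distinguished indices, $\dv V=\cO_q$.
\end{lemma}

\begin{proof}
We have $\dv V=N^{-1/2}\delta v$, where $v_{ij}=V(i,j)+V(j,i)$ and $\delta v=\sum_{i<j}(g_{ij}-\partial_{ij})v_{ij}$. The operator $\delta$ is the adjoint of $\nabla$. It maps the $d$th chaos to the $(d+1)$st, with norm at most $\sqrt{d+1}$. Hence $\nr{\delta v}^2\le\nr{v}^2+\nr{\nabla v}^2$, and
\[
\nr{\dv V}^2\le\frac2N\Big(\nr{V}^2+\sum_l\nr{\nabla_lV}^2\Big).
\]
By Lemma~\ref{l.cheb}\eqref{i.der}, the $N\times N$ matrix $\nabla_l(U_ks^1)$ has Euclidean norm $\lesssim\Lambda^2$. By \eqref{e.gibbs} and Lemma~\ref{l.count}, both $V$ and $\nabla_lV$ are therefore $\cO_q$.
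\end{proof}

\subsection{Proving the recursion \eqref{e.key}}
Fix an odd $n\le L$. Put $T=(s^1)^{\otimes n}$ and $\varepsilon=(m_{n+1}m_{n+2})^{1/2}$, and note that $m_{n+2}\le\varepsilon$. We display only the first index of the tensors below. Let $X_0(i)=\ip{s_i^1T}$, so that $\nr{X_0}^2=m_{n+1}$. For a matrix $A$ depending on $g$, define
\begin{equation}\label{e.XA}
X[A](i)=\sum_{j,j'}A_{jj'}\,\cD_{ij}X_0(j')
=\beta\Ip{\big((s^1\cdot As^1)s_i^1-(s^2\cdot As^1)s_i^2\big)T},
\end{equation}
where the second equality is \eqref{e.gibbs}. Set $X_k=X[U_{k-1}]$ for $1\le k\le L$. By Lemmas~\ref{l.cheb} and~\ref{l.count},
\begin{equation}\label{e.Xk}
X_k=\cO_{n+1},\qquad0\le k\le L.
\end{equation}
We will show that
\begin{equation}\label{e.step}
\nr{X_k}^2-\frac nN\,a_k^2\,m_{n-1}-\rho\nr{X_{k+1}}^2\lesssim\varepsilon,\qquad0\le k<L.
\end{equation}
Multiplying by $\rho^k$ and summing then gives \eqref{e.key}. Indeed, $\rho^L\le e^{-\sqrt L}\le1/N$, so the remainder $\rho^L\nr{X_L}^2$ is $\lesssim m_{n+3}\le\varepsilon$ by \eqref{e.Xk} and \eqref{e.lower}.

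Fix $k<L$. For $k\ge1$, write $A=U_{k-1}$ and $\omega_e=s^e\cdot As^1$. Then
\[
x_i:=\sqrt N\,X_k(i)=\ip{w_iT},\qquad
w_i=\begin{cases}\sigma_i^1,&k=0,\\ \beta(\omega_1\sigma_i^1-\omega_2\sigma_i^2),&k\ge1.\end{cases}
\]
Lemma~\ref{l.site} applies to this family with $q=n$. Averaging \eqref{e.cavity} over $i$, with $f=x_i$, gives
\begin{equation}\label{e.split}
\nr{X_k}^2-\frac1N\sum_i\nr{\EE_ix_i}^2-\frac\rho N\sum_i\nr{\nabla_ix_i}^2\lesssim m_{n+2}.
\end{equation}
It remains to evaluate the two sums.

\subsubsection{The constant part}
The entries of $x_i$ are indexed by $\mathbf j\in\{1,\dots,N\}^n$. Let $\nu(\mathbf j)$ count the occurrences of $i$ in $\mathbf j$. Changing the sign of all $g_{il}$, and of the $i$th spin in every replica, preserves the Gibbs weights and $\omega_e$, and reverses $w_i$. Hence $\EE_ix_i(\mathbf j)=0$ if $\nu(\mathbf j)=0$. Put
\[
S=(s^1)^{\otimes(n-1)},\qquad y_i=\ip{w_i\sigma_i^1S}.
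\]
Setting one index of $x_i$ equal to $i$ gives $N^{-1/2}y_i$. If $n\ge3$, setting two indices equal to $i$ gives a term of order $n+2$. From $|\mathbf1_{\nu\ge1}-\nu|\le\nu(\nu-1)$, we obtain
\begin{equation}\label{e.diag}
\nr{\EE_ix_i}^2-\frac nN\nr{\EE_iy_i}^2\lesssim m_{n+2}.
\end{equation}

Lemma~\ref{l.site} applies to $y_i$ with $q=n-1$. Together with \eqref{e.poincare}, it gives $\EE_iy_i=\bar y+\cO_n$. We claim that
\begin{equation}\label{e.ybar}
\bar y=a_k\ip{S}+\cO_n .
\end{equation}
For $k=0$ this is exact. For $k\ge1$, we have $\bar y=\beta\ip{(\omega_1-\omega_2\,s^1\cdot s^2)S}$. Take $V(i,j)=\ip{s_i^1(As^1)_jS}$. By \eqref{e.gibbs} and Lemma~\ref{l.cheb}\eqref{i.rec},
\[
\dv V=\Ip{\big(s\cdot(WA-\cD A)s\big)S}-\bar y
=\Ip{\big(s\cdot(U_k+B_{k-1})s\big)S}-\bar y .
\]
The left side is $\cO_n$ by Lemma~\ref{l.div}. By Lemma~\ref{l.cheb}\eqref{i.rec}--\eqref{i.conc}, replacing $s\cdot(U_k+B_{k-1})s$ with $a_k$ costs a term of order $n+1$. This proves \eqref{e.ybar}.

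As $n-1$ is even, $\nr{\ip{S}}^2=m_{n-1}$. Insert \eqref{e.ybar} into \eqref{e.diag} and use \eqref{e.lower} to get
\begin{equation}\label{e.const}
\nr{\EE_ix_i}^2-\frac nN\,a_k^2\,m_{n-1}
\lesssim\frac{(m_{n-1}m_n)^{1/2}}{N}+m_{n+2}\lesssim\varepsilon .
\end{equation}

\subsubsection{The linear part}
Let $z_i=\nabla_ix_i$. By \eqref{e.exchange},
\begin{equation}\label{e.zbar}
\frac1N\sum_i\nr{z_i}^2-\nr{\bar z}^2=\frac1N\sum_i\nr{z_i-\bar z}^2\lesssim m_{n+2},
\end{equation}
where $\bar z(l)=\sum_i\cD_{li}X_k(i)$. We claim that
\begin{equation}\label{e.shift}
\bar z=X_{k+1}+\cO_{n+2}.
\end{equation}
For $k=0$, we have $\bar z=X_1$ by definition. For $k\ge1$, differentiating \eqref{e.XA} gives
\[
\bar z(l)=\sum_{i,j,j'}A_{jj'}\,\cD_{li}\cD_{ij}X_0(j')+Y(l),
\]
where $Y$ collects the derivatives of $A$:
\[
Y(l)=\beta\sum_i\Ip{\big((\cD_{li}\omega_1)s_i^1-(\cD_{li}\omega_2)s_i^2\big)T}.
\]
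By Lemma~\ref{l.cheb}\eqref{i.der}, the matrix $(\cD_{li}\omega_e)_{l,i}$ has norm $\lesssim\Lambda^2/N$. Thus $Y$ is a term of order $n+4$. To treat the main sum, let
\[
V(l;i,j)=\sum_{j'}A_{jj'}\,\cD_{li}X_0(j')
=\beta\Ip{(As^1)_j\,(s_l^1s_i^1-s_l^2s_i^2)\,T}.
\]
Taking the divergence in $(i,j)$ and using the product rule, we find
\[
(\dv V)(l)=X[WA-\cD A](l)-\sum_{i,j,j'}A_{jj'}\,\cD_{ij}\cD_{li}X_0(j').
\]
The derivatives commute, so Lemma~\ref{l.cheb}\eqref{i.rec} gives
\[
\bar z=X_{k+1}+X[B_{k-1}]-\dv V+Y.
\]
By \eqref{e.XA}, $X[B_{k-1}]$ is a sum of two terms of order $n+5$. Each of the two terms of $V$ has $n+2$ spin factors besides $As^1$, so $\dv V=\cO_{n+2}$ by Lemma~\ref{l.div}. This proves \eqref{e.shift}.

Combining \eqref{e.Xk}, \eqref{e.zbar} and \eqref{e.shift} yields
\[
\frac1N\sum_i\nr{\nabla_ix_i}^2-\nr{X_{k+1}}^2\lesssim\varepsilon .
\]
With \eqref{e.split} and \eqref{e.const}, this is \eqref{e.step}. The recursion \eqref{e.key} follows, and with it Theorem~\ref{t.main}. \qed

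\appendix
\section{The cycle expansion of the smoothed free energy}\label{s.cycles}
This appendix establishes \eqref{e.cycles}. Fix $\beta$ and $\rho<1$. The variance of $\EE[F(g)|g']$ is the covariance of the two free energies at correlation $\rho^2$. By \eqref{e.price} and Theorem~\ref{t.main},
\[
\Var\,\EE[F(g)|g']=\frac{\beta^2}{2}\int_0^{\rho^2}\big(Nm_2(r)-1\big)\,\dd r
=\sum_{k=2}^{L}\frac{\beta^2a_{k-1}^2\rho^{2k}}{2k}+o(1).
\]
The tails of this sum are uniformly small because $|a_{k-1}|\le2k$. The $C_k$ are orthonormal, and $C_k$ belongs to the $k$th chaos. By Pythagoras' theorem, it suffices to show that, for each fixed $k\ge2$,
\begin{equation}\label{e.coef}
\EE[FC_k]=\beta a_{k-1}/\sqrt{2k}+o(1).
\end{equation}

For $k=2$, integration by parts gives $\sum_e\EE[F(g_e^2-1)]=\beta\EE\ip{H_g}=\beta Na_1/2$, and the normalization of $C_2$ is $\sqrt{N(N-1)}$.

For $k\ge3$, let $M=\ip{\sigma\sigma^{\mathsf T}}$. Let $Q_{ij}$ be the sum of $\prod_{e\in\gamma}W_e$ over the self-avoiding paths $\gamma$ from $i$ to $j$ with $k-1$ edges. There are $(1+o(1))N^k/(2k)$ cycles of length $k$. Integrating by parts in one edge of each cycle, and averaging over the choice of that edge, gives
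\begin{equation}\label{e.coefQ}
\EE[FC_k]=(1+o(1))\,\frac{\beta}{\sqrt{2k}}\,\EE\tr(MQ).
\end{equation}
In $(U_{k-1})_{ij}$, the only monomial that is not orthogonal to a given such path is the path itself. Hence
\[
\EE\Tr(U_{k-1}Q)=\EE|Q|^2=N+O(1).
\]
By Wigner's theorem, $\EE|U_{k-1}|^2=N+o(N)$, so $\EE|Q-U_{k-1}|^2=o(N)$. The entries of $Q-U_{k-1}$ are polynomials of degree less than $k$. By \eqref{e.norm} and Theorem~\ref{t.main}, the projection of $M$ onto such polynomials has squared $L^2$ norm at most $2^kN^2m_2(\frac12)=O(N)$. The Cauchy--Schwarz inequality now gives
\[
\EE\tr(MQ)=\EE\tr(MU_{k-1})+o(1)=a_{k-1}+o(1).
\]
Substituting this into \eqref{e.coefQ} proves \eqref{e.coef}.

\end{document}
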